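\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\SSS}{\mathcal S}
\newcommand{\WW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Wandering domains and critical points]
{Wandering domains of H\'enon maps accumulate on critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every orbit in a wandering Fatou component of a dissipative complex H\'enon map accumulates on a critical point, that is, on a point where dominated splitting breaks down. No further condition is imposed on the map or on its Jacobian. We also show that a Fatou component with a bounded orbit staying away from the critical points is an attracting, parabolic or rotation basin, that Newhouse sinks with multipliers bounded away from the unit circle must approach the critical points, and that an orbit in $J$ staying away from the critical points lies in the closure of the saddles. The main step is a local theorem, valid in every dimension: a compact set with a dominated splitting and one-dimensional center cannot attract a wandering domain.
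\end{abstract}

\maketitle

\section{Introduction}

A complex H\'enon map $f$ is a finite composition of automorphisms of $\C^2$ of the form
$$
(x,y)\mapsto (p(x)-by,\,x),\qquad \deg p\ge 2,\quad b\ne 0 .
$$
Its Jacobian $\delta$ is constant, and $f$ is called \emph{dissipative} if $|\delta|<1$. Dissipative H\'enon maps are the two-dimensional relatives of polynomials, and one would like to know how much of the one-dimensional description of the Fatou set survives for them.

For periodic Fatou components much of it does. Bedford and Smillie \cite{BS2} classified the recurrent ones, and Lyubich and Peters \cite{LP1} classified the non-recurrent ones when $f$ is substantially dissipative, i.e.\ $|\delta|<(\deg f)^{-2}$. Sullivan's No Wandering Domains Theorem \cite{Su} does not survive. After the example of \cite{ABDPR} for endomorphisms, Berger and Biebler \cite{BB} constructed H\'enon maps with wandering components. Like Buzzard's maps with infinitely many sinks \cite{Bu}, these examples come from homoclinic tangencies, which are the two-dimensional counterpart of critical points. This raises the question whether a wandering component can arise in any other way.

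Wandering components are known to be absent for hyperbolic maps \cite{BS1}. Lyubich and Peters \cite{LP2} extended this to substantially dissipative maps with a dominated splitting on the entire Julia set $J$. Both results need the map to have no critical behavior anywhere in $J$. In another direction, Lyubich, Radu and Tanase \cite{LRT} showed that a wandering component cannot converge to the hedgehog of a semi-Cremer fixed point.

\medskip
In this paper we answer the question for all dissipative H\'enon maps. Following Crovisier and Pujals \cite{CP}, we call a point $z$ with bounded full orbit \emph{critical} if there is a unit vector $v$ such that
\begin{equation}\label{eq:critical}
\|Df^n(z)v\|\le|\delta|^{n/2}\qquad\text{for all } n\in\Z .
\end{equation}
Earlier versions of this notion appear in \cite{PRH,Va}. Every orbit of homoclinic tangency contains a critical point, and a compact invariant set is free of critical points exactly when it has a dominated splitting (Lemma \ref{lem:crit}).

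\begin{thm}\label{thm:main}
Let $f$ be any dissipative H\'enon map. Then:

\smallskip\noindent $\bullet$ Every orbit in a wandering Fatou component accumulates on a critical point.

\smallskip\noindent $\bullet$ If a Fatou component contains a bounded forward orbit that accumulates on no critical point, then it is an attracting, parabolic or rotation basin.

\smallskip\noindent $\bullet$ Given $\lambda<1$ and a neighborhood of the critical set, only finitely many attracting cycles avoid this neighborhood and have both multipliers of modulus at most $\lambda$.

\smallskip\noindent $\bullet$ If the closure of the full orbit of $z\in J$ contains no critical point, then $z$ lies in the closure $J^*$ of the saddles.
\end{thm}

The first statement is the heart of the theorem. Together with the third it is purely local, and holds in any dimension. Let $V\subset\C^k$, $k\ge2$, be a bounded open set and let $f:V\to\C^k$ be an open holomorphic map. Write $\Omega$ for the interior of the set of points whose forward orbit stays in $V$. We say that a compact set $\Lambda\subset V$ with $f(\Lambda)\subset\Lambda$ has a \emph{dominated splitting} if there is a continuous splitting $\C^k=E^c_p\oplus E^s_p$, $p\in\Lambda$, with $\dim E^c_p=1$, $Df(E^c_p)=E^c_{f(p)}$, $Df(E^s_p)\subset E^s_{f(p)}$, and
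\begin{equation}\label{eq:dom}
\|Df^n|_{E^s_p}\|\le C_0\,\gamma^n\min\big(1,\|Df^n|_{E^c_p}\|\big),\qquad n\ge0,
\end{equation}
for some constants $C_0>0$ and $\gamma<1$.

\begin{thm}\label{thm:local}
Suppose that $\Lambda$ has a dominated splitting.
\begin{enumerate}
\item[(i)] If the orbit of $z\in\Omega$ converges to $\Lambda$, then the component of $\Omega$ containing $z$ is eventually periodic.
\item[(ii)] For each $\lambda<1$, the set $\Lambda$ contains only finitely many attracting cycles whose multiplier along $E^c$ has modulus at most $\lambda$.
\end{enumerate}
\end{thm}

The condition $\dim E^c=1$ is needed, as is shown by the product of a Berger--Biebler map with a strong linear contraction.

The proof in \cite{LP2} establishes expansion along $E^c$ away from parabolic cycles. That route is closed here, since $\Lambda$ may contain rotation curves and hedgehogs. We start instead from Ye's recent proof of Sullivan's Theorem \cite{Ye1}. Ye measures a wandering domain in the hyperbolic metric of a finitely punctured sphere, and uses the disjointness of its images to bound the total loss of area. The method was applied to bounded orbits of one-dimensional maps by Prochorov, Rempe and Waterman \cite{PRW}, by Ye \cite{Ye2}, and by Drach, Pardo-Sim\'on and U\v cakar (see \cite{Ye1}). From \cite{PRW} we take the idea of using escaping orbits as punctures.

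Two difficulties arise in several variables. First, the punctures must be replaced by disjoint vertical disks, whereas escaping points have no stable manifolds. We show that two escaping orbits suffice, and that for two orbits such disks can be constructed. Second, stable holonomy is only quasiconformal, so the conformal structure on a transversal changes each time the orbit returns to it. There is then no single area form in which the losses could be added up. We bound each loss by a Poincar\'e series of exponent $2$. Convergence only requires an exponent larger than $1$, which leaves room for the quasiconformal distortion. As in \cite{LP2}, the $\lambda$-lemma is used to complete families of vertical disks to artificial laminations.

Theorem \ref{thm:main} says nothing about components that do accumulate on critical points. In particular we do not decide whether a generic H\'enon map is free of wandering components, as hoped in \cite{LP2}, nor do we complete the classification of periodic components for all $|\delta|<1$.

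\medskip
The paper is organized as follows. Section 2 contains the one-dimensional estimate, in a form that is stable under quasiconformal distortion. In Section 3 we collect what we need about H\'enon maps, and in Section 4 we describe the local geometry of a dominated splitting. The escaping vertical disks are constructed in Section 5. In Section 6 we build the laminations and prove the main technical result, Proposition \ref{prop:technical}. Both theorems are deduced from it in Section 7.

\medskip
Finally, we recall that for real surface diffeomorphisms the dynamics near a set with a dominated splitting was described by Pujals and Sambarino \cite{PS}. Theorem \ref{thm:local} can be viewed as a holomorphic version of the Denjoy-type part of their theory.

\section{The one-dimensional estimate}

We write $\D_r=\{|x|<r\}$ and $\D=\D_1$. For a hyperbolic domain $X\subset\C$ we let $\rho_X$ be the density of the metric of curvature $-1$, and $d_X$ the distance; we put $d=d_\D$. If $D\subset X$ is a simply connected domain and $x\in D$, the \emph{size} of $D$ in $X$ is
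$$
s(D,x;X)=\rho_X(x)/\rho_D(x)\in(0,1].
$$
In the next statement the $D_m$ play the role of the images of a wandering disk, the $\psi_m$ are inverse branches, and the $P_m$ are forward invariant punctures.

\begin{prop}\label{prop:1D}
Let $0<\kappa<\frac14$ and $c>0$. There exists $c_*=c_*(\kappa,c)>0$, and for every $N\in\N$ there exists $\eps=\eps(\kappa,c,N)>0$, with the following property.

For $0\le m\le M$ let $P_m\subset\D$ be a finite set, $D_m\subset\D_\kappa\setminus P_m$ a simply connected domain, and $x_m\in D_m$. For $m<M$ let $\psi_m:\D_{4\kappa}\to\D$ be a topological embedding. Assume that:
\begin{enumerate}
\item[(a)] $\psi_m(D_{m+1})=D_m$, $\ \psi_m(x_{m+1})=x_m$, and $\psi_m^{-1}(P_m)\subset P_{m+1}$;
\item[(b)] each composition $\psi_m\circ\dots\circ\psi_n$ is $\frac32$-quasiconformal where it is defined;
\item[(c)] the indices can be colored with $N$ colors so that $P_m=P_n$ and $D_m\cap D_n=\emptyset$ whenever $m\ne n$ have the same color;
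\item[(d)] $\dist(x_m,\partial D_m)\le\eps$ for all $m$;
\item[(e)] $s(D_0,x_0;\D\setminus P_0)\ge c$.
\end{enumerate}
Then $s(D_m,x_m;\D\setminus P_m)\ge c_*$ for all $m\le M$.
\end{prop}

It is essential that the constants depend neither on $M$ nor on the sets $P_m$.

\subsection{Preliminaries}
We will use three standard facts.

\smallskip\noindent (H1) Let $\pi:\D\to X$ be a universal covering with $\pi(0)=x$, and let $\tilde D\ni0$ be the lift of $D$. Then $s(D,x;X)$ is the conformal radius of $\tilde D$ at $0$, so it lies between $\dist(0,\partial\tilde D)$ and $4\dist(0,\partial\tilde D)$. Thus the size is bounded below if and only if each lift of $D$ contains a hyperbolic ball of definite radius around the corresponding lift of $x$.

\smallskip\noindent (H2) By Mori's Theorem, a $\frac32$-quasiconformal homeomorphism $\chi$ of $\D$ fixing $0$ satisfies $|\chi(\zeta)-\chi(\zeta')|\le16|\zeta-\zeta'|^{2/3}$, and so does its inverse. By (H1), a $\frac32$-quasiconformal homeomorphism between hyperbolic domains therefore turns a lower bound for a size into another lower bound, depending only on the first. Moreover, its lift $\tilde\chi$ to the universal coverings satisfies
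$$
\tfrac23\,d(\zeta,\zeta')-A\le d(\tilde\chi(\zeta),\tilde\chi(\zeta'))\le\tfrac32\,d(\zeta,\zeta')+A
$$
with an absolute constant $A$.

\smallskip\noindent (H3) If a domain $Y\subset X$ contains the $d_X$-ball of radius $t$ around $x$, then $\rho_Y(x)\le\rho_X(x)/\tanh(t/2)$, by the Schwarz Lemma.

\smallskip
The first lemma says that punctures can only reduce the effect of cutting a domain. It is a case of the strong submultiplicativity of Kraus and Roth \cite{KR}.

\begin{lemma}\label{lem:shield}
Let $P'\subset P\subset\D$ be finite, $X=\D\setminus P$, $Z=\D\setminus P'$, and let $B\Subset\D$ be a Jordan domain. Then $\rho_{X\cap B}/\rho_X\le\rho_{Z\cap B}/\rho_Z$ on $X\cap B$.
\end{lemma}

\begin{proof}
Let $B'\Subset B$ be a Jordan domain whose boundary avoids $P$, and put $u=\log(\rho_{X\cap B}/\rho_X)$ and $u'=\log(\rho_{Z\cap B'}/\rho_Z)$. Since $d_X\ge d$, the function $u$ is bounded on $X\cap B'$ by (H3). The function $u'$ is non-negative and tends to $\infty$ at $\partial B'$. We have
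$$
\Delta u=\rho_X^2(e^{2u}-1),\qquad \Delta u'=\rho_Z^2(e^{2u'}-1),\qquad\rho_X\ge\rho_Z .
$$
Hence $\max(u-u',0)$ is a bounded subharmonic function on $B'\setminus P$ that vanishes near $\partial B'$. It is therefore zero. Now let $B'$ exhaust $B$.
\end{proof}

\begin{lemma}\label{lem:series}
Let $Y\subset Z$ be hyperbolic domains such that the inclusion induces an isomorphism of fundamental groups. Suppose that $\partial Y\cap Z$ lies within $d_Z$-distance $R$ of a point $o\in Z$, and let $x\in Y$ satisfy $d_Z(x,o)\ge R+1$. Then
$$
\log\frac{\rho_Y(x)}{\rho_Z(x)}\le C(R)\sum_{\tilde x}e^{-2d(\tilde x,\tilde o)},
$$
where $\tilde o$ is one lift of $o$ to the universal covering of $Z$, and $\tilde x$ runs over all lifts of $x$.
\end{lemma}

\begin{proof}
The sum is unchanged if we fix $\tilde x=0$ and let $\tilde o$ run over the lifts of $o$. The preimage $G\subset\D$ of $Y$ is a simply connected domain. The left hand side equals $H(0)$, where $H=g_\D(\cdot,0)-g_G(\cdot,0)$ is the difference of the Green's functions. The function $H$ is bounded and harmonic on $G$, and $H\le g_\D(\cdot,0)$.

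Recall that $g_\D=\log\coth(d/2)$. This is $O(e^{-d})$ for $d\ge1$, and is bounded below for $d\le R$. Each $\zeta\in\partial G\cap\D$ lies within distance $R$ of some $\tilde o$, and for that lift
$$
g_\D(\zeta,0)\le C'(R)\,e^{-d(0,\tilde o)}\,g_\D(\zeta,\tilde o).
$$
Also $H$ tends to $0$ at $\partial G\cap\partial\D$. By the Maximum Principle,
$H\le C'(R)\sum_{\tilde o}e^{-d(0,\tilde o)}g_\D(\cdot,\tilde o)$ on $G$. Evaluating at $0$ gives the claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:1D}}
Unless stated otherwise, constants in this proof depend only on $\kappa$ and $c$.

We first make the maps conformal. Let $\mu_M=0$. For $m<M$ let the Beltrami coefficient $\mu_m$ be the push-forward of $\mu_{m+1}$ on $\psi_m(\D_{4\kappa})$, and $0$ on the rest of $\D$. At almost every point $\mu_m$ is either $0$ or the Beltrami coefficient of the inverse of one of the compositions in (b). Hence there is a $\frac32$-quasiconformal homeomorphism $\chi_m$ of $\D$ with coefficient $\mu_m$, and $\chi_m\circ\psi_m\circ\chi_{m+1}^{-1}$ is conformal. A star will denote the image under $\chi_m$ of an object with index $m$. Put
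$$
X_m=\D\setminus P_m,\qquad Y_m=X_m\cap\D_{4\kappa},\qquad Z_m=\D\setminus(P_m\cap\D_{2\kappa}),
$$
$$
s_m=s(D_m^*,x_m^*;X_m^*),\qquad u_m=\log\frac{\rho_{Y_m^*}(x_m^*)}{\rho_{X_m^*}(x_m^*)} .
$$
By (a), $\psi_{m-1}$ maps $Y_m$ into $X_{m-1}$ and $D_m$ onto $D_{m-1}$. The Schwarz Lemma gives
\begin{equation}\label{eq:step}
s_{m-1}\le s(D_m^*,x_m^*;Y_m^*)=e^{u_m}s_m .
\end{equation}
By (e) and (H2) we have $s_0\ge2c_1$ for a constant $c_1>0$. We will prove by induction that $s_n\ge c_1$ for all $n$, which gives the proposition by (H2). So assume that $s_0,\dots,s_{n-1}\ge c_1$. By \eqref{eq:step} it suffices to show that $u_1+\dots+u_n\le\log2$. Below, $1\le m\le n$.

\smallskip
\emph{Step 1: the domains contain balls.} By \eqref{eq:step} and (H2), the size of $D_m$ in $Y_m$ is bounded below. The domain $Y_m\subset Z_m$ contains $Z_m\cap\D_{2\kappa}$, and hence a $d_{Z_m}$-ball of definite radius around $x_m$. By (H3),
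\begin{equation}\label{eq:c2}
s(D_m,x_m;Z_m)\ge c_2>0 .
\end{equation}
By (H1) there is a constant $r>0$ such that each lift of $D_m$ to the universal covering of $Z_m$ contains the ball of radius $r$ around the corresponding lift of $x_m$.

\smallskip
\emph{Step 2: the balls are far from the cut.} Let $o=4\kappa$. The circle $\partial\D_{4\kappa}$ has Euclidean distance at least $\min(2\kappa,1-4\kappa)$ from $\partial Z_m$. So its length in $Z_m$ is bounded, and the universal covering $\pi:\D\to Z_m$ with $\pi(0)=o$ has $|\pi'(0)|$ bounded below. These coverings are bounded and locally injective. By the theorems of Montel and Hurwitz, $|\pi'|$ is bounded below on each compact subset of $\D$, uniformly in $P_m$. Thus for every $T$ there is $C(T)$ such that $\rho_{Z_m}\le C(T)$ within distance $T$ of $o$. On the other hand, \eqref{eq:c2}, (d) and Koebe's Theorem give $\rho_{Z_m}(x_m)\ge c_2/(2\eps)$. Hence, given $T$, we can choose $\eps$ so small that
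$$
d_{Z_m}(x_m,o)\ge T .
$$

\smallskip
\emph{Step 3: summation.} By Lemma \ref{lem:shield}, $u_m$ can only increase if we replace the pair $Y_m^*\subset X_m^*$ by the pair $(Z_m\cap\D_{4\kappa})^*\subset Z_m^*$. By Step 2 and (H2), Lemma \ref{lem:series} applies to the latter pair with a constant $R$, provided $T$ is large. Using (H2) once more to remove the stars, we get
$$
u_m\le C\sum_{\tilde x_m}e^{-\frac43d(\tilde x_m,0)},
$$
where $\tilde x_m$ runs over $\pi^{-1}(x_m)$.

Now add these bounds over the indices $m\le n$ of one color. They share the same domain $Z_m$, and all lifts of all their domains $D_m$ are pairwise disjoint. So the points $\tilde x_m$ are centers of disjoint balls of radius $r$, and lie at distance at least $T$ from $0$. Comparing the sum with an integral against hyperbolic area, and adding over the colors, we obtain
$$
u_1+\dots+u_n\le C'N\int_{T-r}^\infty e^{-\frac43t}\sinh t\,dt\le C''Ne^{-T/3}.
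$$
We choose $T$ so that this is at most $\log2$, and then $\eps$ as in Step 2. Neither choice depends on $n$, and the induction is complete. \qed

\section{H\'enon maps: background}

Let $f$ be a dissipative H\'enon map. We write $K^+$ and $K^-$ for the sets of points with bounded forward and backward orbits, $K=K^+\cap K^-$ and $J=\partial K^+\cap\partial K^-$. The set $K$ is compact, and the iterates $f^{\pm n}$, $n\ge0$, are uniformly bounded on compact subsets of $K^\pm$. Each iterate of $f$ has finitely many fixed points. See \cite{FM,BS1}. Apart from the escaping set, which is connected and invariant, the Fatou components are the components of the interior of $K^+$.

\subsection{Periodic components and saddles}
An invariant Fatou component $U$ is an \emph{attracting basin} if its orbits converge to an attracting fixed point. It is a \emph{rotation basin} if they converge to a disk or an annulus in $U$ on which $f$ acts as an irrational rotation. It is a \emph{parabolic basin} if they converge to a fixed point in $\partial U$ with one multiplier equal to $1$. For periodic components the same terms refer to an iterate. We will use the following results, none of which requires substantial dissipativity.

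\smallskip\noindent (A) If some orbit in an invariant component $U\subset K^+$ has a limit point in $U$, then $U$ is an attracting or a rotation basin \cite{BS2}.

\smallskip\noindent (B) If all orbits in an invariant component $U\subset K^+$ converge to one point of $\partial U$, then $U$ is a parabolic basin. This is the two-dimensional Snail Lemma of \cite{LP1}.

\smallskip\noindent (C) Let $p$ be a saddle. A holomorphic disk that meets both $K^+$ and its complement has a transverse intersection with $W^s(p)$. The same holds for $K^-$ and $W^u(p)$. See \cite[\S9]{BLS} and \cite[\S5]{DL}.

\subsection{Critical points}

\begin{lemma}\label{lem:crit}
A compact set $\Lambda=f(\Lambda)$ has a dominated splitting if and only if it contains no critical point.
\end{lemma}

\begin{proof}
The cocycle $|\delta|^{-1/2}Df$ has determinant of modulus $1$. By the Sacker--Sell criterion, in the form given in \cite{DFLY}, such a cocycle over a compact base is uniformly hyperbolic if and only if no unit vector has all its forward and backward images of norm at most $1$. By \eqref{eq:critical}, this means that $\Lambda$ contains no critical point. Uniform hyperbolicity means that there is a continuous invariant splitting with
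$$
\|Df^n|_{E^s}\|\le C\gamma^n|\delta|^{n/2},\qquad\|Df^n|_{E^c}\|\ge C^{-1}\gamma^{-n}|\delta|^{n/2}
$$
for some $\gamma<1$. The product of these two norms is comparable to $|\delta|^n$, and $|\delta|<1$, so this is equivalent to \eqref{eq:dom}.
\end{proof}

\section{Dominated splitting}

In Sections 4--6 we work in the setting of Theorem \ref{thm:local}. Note that $f(\Omega)\subset\Omega$, and that the iterates form a normal family on $\Omega$.

\subsection{Charts}
For each point $q$ choose a nearest point $p\in\Lambda$ and orthonormal bases of $E^c_p$ and $E^s_p$. They define affine coordinates $(x,y)\in\C\times\C^{k-1}$ centered at $q$, which we call the \emph{chart at $q$}. In a chart we use the norm $\max(|x|,|y|)$, and $B_h(q)$ is the \emph{box} $\{|x|<h,\ |y|<h\}$.

From now on $C$ denotes constants that depend only on the minimal angle between $E^c$ and $E^s$. Chart norms and the Euclidean norm agree up to such a factor. We fix $\theta>0$ so small that $C\theta<10^{-6}$ for each of the finitely many constants $C$ that occur below. Every sufficiently high iterate of $f$ satisfies
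$$
\|Df|_{E^s_p}\|\le\tfrac\theta2\min\big(1,\|Df|_{E^c_p}\|\big),\qquad p\in\Lambda,
$$
and we replace $f$ by such an iterate. We also replace $V$ by the set of points whose intermediate iterates lie in $V$, so that $\Omega$ is unchanged. It suffices to prove Theorem \ref{thm:local} for the iterate.

Let $\sigma>0$ be the minimum of $\min(1,\|Df|_{E^c_p}\|)$ over $\Lambda$. Let $\NN$ be the closed $r_0$-neighborhood of $\Lambda$. We choose $r_0$ so small that the $3r_0$-neighborhood of $\Lambda$ is relatively compact in $V$, and let $L\ge1$ bound $\|Df\|$ there. By uniform continuity we may also assume the following for $q,q'\in\NN$.

\smallskip\noindent (N1) If $|q-q'|\le r_0$, the linear part of the change of charts is $\theta$-close to a map $(x,y)\mapsto(e^{it}x,Ay)$ with $A$ unitary.

\smallskip\noindent (N2) If $|f(q)-q'|\le r_0$, then on the ball of radius $r_0$ around $q$, in the charts at $q$ and $q'$,
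$$
f(x,y)=\big(\alpha x+u(x,y),\ v(x,y)\big).
$$
Here $\alpha$ is a constant with $\alpha_*:=\min(1,|\alpha|)\ge\sigma$, and $u,v$ are $\theta\alpha_*$-Lipschitz.

\smallskip
A vector is \emph{horizontal} if $|y|\le|x|$. By (N2), if the difference of two points is horizontal, then the difference of their images satisfies $|y|\le2\theta|x|$, and its norm is multiplied by at least $|\alpha|/2$. The same holds for tangent vectors.

\subsection{Vertical disks}
By a \emph{graph} we mean a set $\{x=g(y)\}$ with $g$ holomorphic. Its \emph{slope} is the Lipschitz constant of $g$, and its \emph{label} is $g(0)$.

\begin{lemma}\label{lem:pullback}
Let $q,q'\in\NN$ and $h\le\theta r_0$, and suppose that $f(q)\in B_{\theta\sigma h}(q')$. Then $f(B_h(q))\subset\{|y|<2\theta h\}$. Let $W'$ be a graph over $\{|y|<h/4\}$ in the chart at $q'$, with slope at most $1$ and label $\xi$, where $|\xi|\le\sigma h/2$. Then
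$$
W=B_h(q)\cap f^{-1}(W')
$$
is a graph over $\{|y|<h\}$ of slope at most $2\theta$, contained in $\{|x|\le|\xi|/\sigma+4\theta h\}$. The map $f$ multiplies distances on $W$ by at most $\theta$.
\end{lemma}

\begin{proof}
On the box we have $|u|,|v|<2\theta\alpha_*h$. If $W'=\{x=g(y)\}$, then $W$ is given by
$$
x=\big(g(v(x,y))-u(x,y)\big)/\alpha .
$$
The right hand side is $2\theta$-Lipschitz and is bounded by $|\xi|/\sigma+4\theta h<h$. The Contraction Principle gives the graph and the bound on its slope. The last claim holds because distances on $W'$ are measured by the coordinate $y$.
\end{proof}

We call $W$ the \emph{pullback} of $W'$.

\begin{defn}
A \emph{vertical disk of size $h\le\theta r_0$ based at $q\in\NN$} is a graph over $\{|y|<h\}$ in the chart at $q$, with label $0$ and slope at most $1$. Two vertical disks are \emph{compatible} if they coincide near each of their common points.
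\end{defn}

For $k>2$ these disks are really balls. If $q,f(q)\in\NN$, a vertical disk based at $f(q)$ pulls back to a vertical disk of the same size based at $q$. We will often use the following consequence of (N1). A vertical disk of size $h$ and slope at most $2\theta$, viewed in a nearby chart, is a graph of slope at most $C\theta$. Its domain contains the ball of radius $3h/4$ around the $y$-coordinate of the base point.

If two compatible disks contain graphs over the same ball, then these graphs are equal or disjoint. A family of disjoint graphs over $\{|y|<h\}$ is a holomorphic motion of the set of labels. By the $\lambda$-lemma \cite{MSS,BR} the graphs depend continuously on their labels, and on the interior of the set of labels the map $g(0)\mapsto g(y)$ is $\frac{h+|y|}{h-|y|}$-quasiconformal. We also need the \emph{Extension Theorem}: after restriction to $\{|y|<h/3\}$, the family can be completed to a family of disjoint graphs filling $\C\times\{|y|<h/3\}$. This is due to Bers and Royden \cite{BR} for $k=2$; for balls of higher dimension see \cite{Sug,Mi}.

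\subsection{Stable disks}

\begin{lemma}\label{lem:stable}
Let $h\le\theta r_0$. To each point $q$ whose forward orbit lies in $\NN$ one can assign a vertical disk $W^s_h(q)$ of size $h$ based at $q$, which is the pullback of $W^s_h(f(q))$. Any two of these disks are compatible.
\end{lemma}

\begin{proof}
Pull back the flat disk based at $f^n(q)$ along the orbit, and let $n\to\infty$ along a diagonal subsequence. This gives a sequence of vertical disks along the orbit of $q$, each the pullback of the next. It remains to prove that the initial disks $W,W'$ of two such sequences, along the orbits of $q$ and $q'$, are compatible; for $q=q'$ this gives uniqueness.

Let $\zeta\in W\cap W'$, and use the charts along the orbit of $q$. All disks of both sequences have slope at most $C\theta$ there, so by (N2) distances along them are multiplied at each step by at most $\theta|\alpha|$. If $W$ and $W'$ differ near $\zeta$, choose a point on each, with equal $y$-coordinates and different $x$-coordinates. The distance between these two points is multiplied at each step by at least $|\alpha|/2$, and their distances to the orbit of $\zeta$ by at most $\theta|\alpha|$. This contradicts the triangle inequality.
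\end{proof}

The orbit of a point of a stable disk stays within $Ch$ of the orbit of the base point, and hence in $V$. In a fixed chart the stable disks depend continuously on their base points, by compatibility and Hurwitz's Theorem.

\begin{lemma}\label{lem:thick}
For every $\eps_1>0$ there exists $\eta>0$ with the following property. Let $\varphi:\D\to\NN$ be holomorphic, and suppose that all points of $\varphi(\D)$ have their forward orbits in $\NN$. If $\varphi'(0)$ is horizontal in the chart at $\varphi(0)$ and has Euclidean length at least $\eps_1$, then $\Omega$ contains the ball of radius $\eta$ around $\varphi(0)$.
\end{lemma}

\begin{proof}
Let $h=\theta r_0$, work in the chart at $\varphi(0)$, and let $\xi$ be the first coordinate of $\varphi'(0)$. As $\varphi$ is bounded, there is $t_0=t_0(\eps_1)>0$ such that for $|t|\le t_0$ the point $\varphi(t)$ lies in $B_{\theta h}(\varphi(0))$, at distance at most $|t\xi|/10$ from $t\varphi'(0)$. The disk $W^s_h(\varphi(t))$ contains a graph $x=g_t(y)$ over $\{|y|<h/2\}$ of slope at most $C\theta$. For $|t|=t_0$ and $|y|\le t_0|\xi|$ we get $|g_t(y)-t\xi|<t_0|\xi|/2$. By a degree argument the continuous map $t\mapsto g_t(y)$ takes every value of modulus less than $t_0|\xi|/2$. So the box of radius $t_0|\xi|/2$ is covered by stable disks, and lies in $\Omega$.
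\end{proof}

\section{Escaping chains of vertical disks}

We fix the scales
$$
r_1=\frac{r_0}{L},\qquad r_2=\frac{r_1}{10L},\qquad h_1=\theta r_2,\qquad h_2=\theta h_1 .
$$
Pulling back a vertical disk along a finite orbit produces a chain of disks, which may cross each other. The next lemma removes the crossings without moving the end of the chain by much.

\begin{lemma}\label{lem:truncate}
Let $a_0,\dots,a_n$ be an orbit segment in $\NN$. Let $W_n$ be a vertical disk of size $h$ based at $a_n$, and let $W_j$ be its successive pullbacks, based at $a_j$. Then there is $l\le n$ such that $W_0,\dots,W_l$ are pairwise disjoint and $|a_l-a_n|\le Ch$.
\end{lemma}

\begin{proof}
If all the disks are disjoint, take $l=n$. Otherwise let $j$ be the least index for which $W_j$ meets some $W_i$ with $i<j$, say at $\zeta$. For $0\le t\le n-j$ the point $f^t(\zeta)$ lies within $C\theta^th$ of both $a_{i+t}$ and $a_{j+t}$, so
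$$
|a_{i+t}-a_{j+t}|\le C\theta^th .
$$
Let $l\in[i,j)$ be congruent to $n$ modulo $j-i$. Adding these inequalities along the progression from $l$ to $n$ gives $|a_l-a_n|\le Ch$.
\end{proof}

We say that a point \emph{escapes} if its orbit reaches a point at distance more than $r_1$ from $\Lambda$. A vertical disk is \emph{terminal} if its base point has distance at least $r_2/2$ from $\Lambda$.

\begin{prop}\label{prop:chains}
Let $a$ and $a'$ be escaping points at distance less than $r_2/2$ from $\Lambda$. There is a finite family $\WW$ of pairwise compatible vertical disks, of sizes $h_1$ and $h_2$, such that:
\begin{enumerate}
\item[(i)] $\WW$ contains disks based at $a$ and at $a'$;
\item[(ii)] each non-terminal disk of $\WW$ is the pullback of a disk of $\WW$, its \emph{successor}, and passing repeatedly to successors leads to a terminal disk.
\end{enumerate}
\end{prop}

\begin{proof}
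\emph{The first chain.} Follow the orbit of $a$ until its distance to $\Lambda$ first exceeds $r_1$. This segment lies in $\NN$. Pull back the flat disk of size $2h_1$ based at its last point, and apply Lemma \ref{lem:truncate}. We obtain pairwise disjoint disks $\hat W_0,\dots,\hat W_l$ of slope at most $2\theta$, the last one based at distance at least $r_1/2$ from $\Lambda$. Let $W_j\subset\hat W_j$ be the concentric disks of size $h_1$. Each $W_j$ with $j<l$ is the pullback of $W_{j+1}$.

\smallskip
\emph{The second chain.} Let $n$ be the first time at which the orbit of $a'$ has distance more than $r_2$ from $\Lambda$, and let $q=f^n(a')$. Up to time $n$ this orbit stays within $r_1/10$ of $\Lambda$.

Consider the indices $j$ for which $W_j$ meets $B_{h_2}(q)$. For each of them $\hat W_j$ contains a graph over $\{|y|<30h_2\}$ in the chart at $q$. This graph lies in $\{|x|<2h_2\}$ and contains $W_j\cap B_{h_2}(q)$. Add to these disjoint graphs all constant graphs with $|x|\ge2h_2$, and apply the Extension Theorem. The resulting graph with label $0$ is bounded by $2h_2$ over $\{|y|<10h_2\}$. By the Cauchy estimates its restriction to $\{|y|<h_2\}$ is a vertical disk $W'_n\subset B_{h_2}(q)$ based at $q$. By construction, if $W'_n$ meets some $W_j$ then $W'_n\subset\hat W_j$. Let $W'_{n-1},\dots,W'_0$ be its successive pullbacks along the orbit of $a'$.

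\smallskip
\emph{Compatibility.} Let $\zeta\in W'_i\cap W_j$. No disk of the second chain meets $W_l$, as that disk is too far from $\Lambda$. Hence we can follow both chains for $t=n-i$ steps, and $f^t(\zeta)\in W'_n\cap W_{j+t}$. These two disks coincide near $f^t(\zeta)$. Near $\zeta$, both $W'_i$ and $W_j$ equal the preimage under $f^t$ of this common germ. So they are compatible.

Finally, apply Lemma \ref{lem:truncate} to the second chain. We keep pairwise disjoint disks $W'_0,\dots,W'_{l'}$, the last one based at distance at least $r_2-Ch_2\ge r_2/2$ from $\Lambda$. The family $\WW=\{W_0,\dots,W_l,W'_0,\dots,W'_{l'}\}$ has the required properties.
\end{proof}

\section{Artificial laminations and the size bound}

We fix further constants
$$
h=\theta h_2,\qquad w=\frac h{100},\qquad\kappa=\frac\sigma{40},\qquad\tau=\frac{\theta^2\sigma h}{L},
$$
and a finite $\tau$-dense subset $Q\subset\Lambda$. A number $\eps_1\in(0,\tau]$ will be chosen at the end of the section. Let $\eta$ correspond to $\eps_1$ as in Lemma \ref{lem:thick}.

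\begin{defn}
Let $z_0\in\Omega$, let $z_m=f^m(z_0)$, and let $U_m$ be the component of $\Omega$ containing $z_m$. The orbit is \emph{$\eps_1$-thin} if for all $m\ge0$ we have $\dist(z_m,\Lambda)\le\tau$ and $U_m$ contains no ball of radius $\eta$.
\end{defn}

Throughout this section $(z_m)$ is an $\eps_1$-thin orbit.

\subsection{Two escaping points}
We identify $\xi\in\D_w$ with the point $(\xi,0)$ of the chart at $z_0$.

\begin{lemma}\label{lem:two}
There are $R\in(0,\eps_1)$ and escaping points $a,a'\in\D_{4R}$ with $|a-a'|\ge R/4$, such that $f^m(\D_{R/2})$ lies within $\eps_1$ of $z_m$ for all $m\ge0$.
\end{lemma}

\begin{proof}
Let $E\subset\D_w$ be the set of escaping points. The iterates are equicontinuous at $z_0$, so $0\notin\overline E$. Let $G$ be the component of $\D_w\setminus\overline E$ containing $0$. Points of $G$ have their orbits in $\NN$, so Lemma \ref{lem:thick} shows that $G\subset\Omega$, and hence $G\subset U_0$. The vectors $\partial_xf^m(\xi)$, $\xi\in G$, are horizontal. Since the orbit is thin, the same lemma gives
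\begin{equation}\label{eq:derivative}
|\partial_xf^m(\xi)|\cdot\dist(\xi,\partial G)<\eps_1,\qquad\xi\in G,\ m\ge0 .
\end{equation}
Let $R=\dist(0,\partial G)$. Then \eqref{eq:derivative} shows that $R<\eps_1$, and gives the claim about $f^m(\D_{R/2})$. As $4R<w$, there is $a_*\in\overline E$ with $|a_*|=R$.

Suppose that $E\cap\D_{4R}$ is contained in the closed disk of radius $R/2$ around $a_*$. Then each point of the circle $\partial\D_{3R}$ can be joined to $0$ by a path in $G$ of length less than $13R$ that stays at distance at least $R/2$ from $\partial G$. By \eqref{eq:derivative}, $f^m$ maps this circle to within $26\eps_1$ of $z_m$. By the Maximum Principle and induction on $m$, each $f^m$ is defined on the closed disk $\overline\D_{3R}$ and satisfies the same bound there. So no point of $\D_{3R}$ escapes, contradicting $a_*\in\overline E$.

Hence there is $a'\in E\cap\D_{4R}$ with $|a'-a_*|>R/2$. Take $a\in E$ with $|a-a_*|<R/4$.
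\end{proof}

Let $\WW$ be the family given by Proposition \ref{prop:chains} for these two points.

\subsection{The laminations}
Put $q_m=z_0$ whenever $z_m=z_0$. For all other $m$ choose $q_m\in Q$ with $|z_m-q_m|\le2\tau$. At time $m$ we work in the chart at $q_m$. Since $|f(q_m)-q_{m+1}|\le4L\tau$, we have $f(q_m)\in B_{\theta\sigma h}(q_{m+1})$, as required in Lemma \ref{lem:pullback}. We single out two families of graphs over $\{|y|<h\}$.

\smallskip\noindent $\bullet$ $\PP_m$ consists of the graphs contained in those disks of $\WW$ whose base point lies in $B_w(q_m)$. Such disks are not terminal. Let $P_m$ be the set of labels of these graphs that lie in $\D_w$. It is finite, and depends on $m$ only through $q_m$.

\smallskip\noindent $\bullet$ $\SSS_m$ consists of the graphs contained in the stable disks $W^s_{h_2}(f^m(\xi))$, $\xi\in\D_{R/2}$. Let $D_m$ be the set of their labels, and let $x_m\in D_m$ correspond to $\xi=0$. We have $D_0=\D_{R/2}$ and $D_m\subset\D_{C\tau}\subset\D_{\kappa w}$.

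\smallskip
All these graphs have slope at most $C\theta$ and lie in $\{|x|<2w\}$. Within each family distinct graphs are disjoint, by compatibility. The two families are also disjoint from each other. Indeed, the orbit of a point of a graph in $\SSS_m$ stays within $Ch_2$ of $\Lambda$, whereas the orbit of a point of a disk in $\WW$ reaches a terminal disk, and so gets to distance at least $r_2/2-Ch_1$. In particular $D_m\cap P_m=\emptyset$. The graphs of $\SSS_m$ are exactly the pullbacks of the graphs of $\SSS_{m+1}$.

By a \emph{lamination} we mean a family of disjoint graphs, its \emph{leaves}, that fills $\C\times\{|y|<h/3\}$ and contains all constant graphs with $|x|\ge3w$. The other leaves are bounded by $3w$, so every leaf has slope at most $1$ over $\{|y|<h/4\}$. By Lemma \ref{lem:pullback}, a leaf at time $m+1$ with label in $\D_{4\kappa w}$ has a pullback at time $m$, and this pullback lies in $\{|x|<w/5\}$. We say that a graph over $\{|y|<h\}$ is a leaf if its restriction is.

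\begin{lemma}\label{lem:laminations}
For every $M$ there are laminations $\LL_0,\dots,\LL_M$ such that the graphs of $\PP_m$ and $\SSS_m$ are leaves of $\LL_m$, and such that the following holds for $m<M$. If $\ell'$ is a leaf of $\LL_{m+1}$ with label in $\D_{4\kappa w}$, then its pullback $\ell$ is a leaf of $\LL_m$. Moreover, $\ell\in\PP_m$ implies $\ell'\in\PP_{m+1}$.
\end{lemma}

\begin{proof}
We obtain $\LL_M$ by applying the Extension Theorem to $\PP_M$, $\SSS_M$ and the constant graphs. Suppose that $\LL_{m+1}$ has been constructed. Pullbacks of distinct leaves are disjoint. We claim that if a pullback $\ell$ as in the statement meets a graph $\Gamma\in\PP_m$, then $\ell=\Gamma$ and $\ell'\in\PP_{m+1}$.

Let $\zeta\in\ell\cap\Gamma$, let $W\in\WW$ be a disk giving rise to $\Gamma$, let $p$ be its base point and $W^+$ its successor. The point $f(\zeta)$ lies on $\ell'$ and has $|y|<2\theta h$, so it has norm at most $w/10+2\theta h$. Since $f$ contracts $W$, the base point $f(p)$ of $W^+$ lies within $C\theta h$ of $f(\zeta)$. Thus $f(p)\in B_w(q_{m+1})$, and $W^+$ gives rise to a graph of $\PP_{m+1}$. This graph is a leaf of $\LL_{m+1}$ through $f(\zeta)$, so it is $\ell'$. Hence $f(\Gamma)\subset\ell'$, and $\Gamma=\ell$. This proves the claim.

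We can therefore apply the Extension Theorem to the pullbacks, the graphs of $\PP_m$ and the constant graphs, and obtain $\LL_m$. The graphs of $\SSS_m$ are among the pullbacks.
\end{proof}

Define $\psi_m:\D_{4\kappa w}\to\D_w$ by sending the label of $\ell'$ to the label of its pullback $\ell$. This map is continuous and injective, and
\begin{equation}\label{eq:psi}
\psi_m(D_{m+1})=D_m,\qquad\psi_m(x_{m+1})=x_m,\qquad\psi_m^{-1}(P_m)\subset P_{m+1}.
\end{equation}
By induction each $D_m$ is a simply connected domain. The union of the leaves with labels in $D_m$ is then open and connected. It contains $z_m$, and its points have their orbits in $V$. Hence
\begin{equation}\label{eq:inU}
D_m\times\{0\}\subset U_m .
\end{equation}
The maps $\psi_m$ depend on $M$, but $P_m$, $D_m$ and $x_m$ do not.

Because the laminations are invariant, dilatation does not accumulate under composition.

\begin{lemma}\label{lem:qc}
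Each composition $\psi_m\circ\dots\circ\psi_{n-1}$ is $\frac32$-quasiconformal where it is defined.
\end{lemma}

\begin{proof}
The inverse of the composition sends $\xi$ to the label of the leaf of $\LL_n$ through $f^{n-m}(\xi,0)$. Locally, $\xi\mapsto f^{n-m}(\xi,0)$ is a conformal parametrization of a curve $S=\{y=\beta(x)\}$ with $|\beta|<2\theta h$ and $|\beta'|\le2\theta$. So it suffices to bound the dilatation of the map from $S$ to the labels, near a point $(\hat x,\hat y)\in S$.

For $|t|<1/(4\theta)$ consider the curve $y=\hat y+t(\beta(x)-\hat y)$. Its derivative is at most $\frac12$, and the leaves have slope at most $1$. By the Contraction Principle, each leaf passing close to $(\hat x,\hat y)$ meets this curve in a unique nearby point, which depends holomorphically on $t$. Distinct leaves give points with distinct $x$-coordinates, so these coordinates form a holomorphic motion. Taking $t=1$, we see that the holonomy from the line $\{y=\hat y\}$ to $S$ is $\frac{1+4\theta}{1-4\theta}$-quasiconformal near $\hat x$. The holonomy from $\{y=0\}$ to $\{y=\hat y\}$ is $\frac{1+6\theta}{1-6\theta}$-quasiconformal. The product of these two bounds is less than $\frac32$.
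\end{proof}

\subsection{The size bound}
We can now prove the main technical result.

\begin{prop}\label{prop:technical}
There is $c_*>0$ such that for every $n_0\in\N$ one can choose $\eps_1$ with the following property. If $(z_m)$ is an $\eps_1$-thin orbit, and no component occurs more than $n_0$ times among $U_0,\dots,U_M$, then
$$
s(D_m,x_m;\D_w\setminus P_m)\ge c_*\qquad\text{for all } m\le M .
$$
\end{prop}

\begin{proof}
We rescale $\D_w$ to $\D$ and verify the hypotheses of Proposition \ref{prop:1D}. Condition (a) is \eqref{eq:psi}, and (b) is Lemma \ref{lem:qc}.

The set $P_0$ contains the points $a,a'$ of Lemma \ref{lem:two}. The density $\rho_{\C\setminus\{a,a'\}}(0)$ is at least an absolute constant times $1/R$, while $\rho_{D_0}(0)=4/R$. So (e) holds with an absolute constant $c$. We put $c_*=c_*(\kappa,c)$.

Color the index $m$ by the pair consisting of $q_m$ and the number of $j<m$ with $U_j=U_m$. There are at most $N=n_0(\#Q+1)$ colors. Two indices of the same color have the same chart, and hence the same set $P_m$. They have different components $U_m$, so their domains $D_m$ are disjoint by \eqref{eq:inU}. This is (c).

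Finally, let $\eps=\eps(\kappa,c,N)$ and choose $\eps_1=\min(\tau,\eps w)$. The points of $D_m\times\{0\}$ have their orbits in $\NN$. If $D_m$ contained the disk of radius $\eps w$ around $x_m$, then $U_m$ would contain a ball of radius $\eta$, by Lemma \ref{lem:thick} and \eqref{eq:inU}. Since the orbit is thin, (d) follows.
\end{proof}

\section{Consequences}

Since $V$ is bounded, for each $\eta>0$ only finitely many components of $\Omega$ contain a ball of radius $\eta$.

\begin{proof}[Proof of Theorem \ref{thm:local}(i)]
Suppose that the points of the orbit lie in pairwise distinct components of $\Omega$. Take $n_0=1$ in Proposition \ref{prop:technical}. After discarding finitely many points the orbit is $\eps_1$-thin, and the proposition applies for every $M$. So $D_m$ has size at least $c_*$ in $\D_w\setminus P_m$ for all $m\ge0$.

Infinitely many $m$ have the same $q_m$, and thus the same $X=\D_w\setminus P_m$. Their domains $D_m$ are pairwise disjoint by \eqref{eq:inU}. By (H1) each of them has hyperbolic area in $X$ bounded below. But they all lie in $X\cap\D_{\kappa w}$, which has finite hyperbolic area because $P_m$ is finite. This is a contradiction.
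\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(ii)]
Choose $n$ with $\lambda^n<c_*/8$, and take $n_0=n+1$ in Proposition \ref{prop:technical}. An attracting periodic point lies in $\Omega$. By normality it attracts its entire component under the corresponding iterate, so distinct attracting periodic points lie in distinct components. Hence all but finitely many attracting cycles in $\Lambda$ are $\eps_1$-thin.

Let $(z_m)$ be such a thin cycle, with period $\nu$ and multiplier $\mu$ along $E^c$. We will show that $|\mu|>\lambda$. The proposition applies with $M=n\nu$. We have $q_M=z_0$, $P_M=P_0$ and $x_M=0$. Since $D_0\subset\D_w\setminus P_0$, it follows that $\rho_{D_M}(0)\le\rho_{D_0}(0)/c_*$. By Koebe's Theorem,
$$
\dist(0,\partial D_M)\ge c_*R/8 .
$$

For $\xi\in D_0$ let $F(\xi)$ be the $x$-coordinate of $f^M(\xi)$. The $x$-axis of the chart at $z_0$ is $E^c_{z_0}$, so $F'(0)=\mu^n$. For $\xi\ne0$ the vector $f^M(\xi)-z_0$ is non-zero and horizontal. Therefore $F(\xi)/\xi$ has no zeros, and the label of the graph of $\SSS_M$ through $f^M(\xi)$ has modulus at most $2|F(\xi)|$. By the Minimum Principle, each circle $|\xi|=t<R/2$ contains a point with $|F(\xi)|\le|\mu|^nt$. The map from $\xi$ to the label is a homeomorphism $D_0\to D_M$, so letting $t\to R/2$ gives
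$$
\dist(0,\partial D_M)\le|\mu|^nR .
$$
Thus $|\mu|^n\ge c_*/8>\lambda^n$.
\end{proof}

From now on $f$ is a dissipative H\'enon map, and $V$ is a bidisk containing $K$. Then $\Omega$ lies in the interior of $K^+$. Conversely, by equicontinuity every orbit in the interior of $K^+$ eventually enters $\Omega$. The four corollaries below together make up Theorem \ref{thm:main}.

\begin{corollary}\label{cor:wandering}
Every orbit in a wandering Fatou component accumulates on a critical point.
\end{corollary}

\begin{proof}
The limit set $\Lambda$ of the orbit is compact and invariant. If it contains no critical point, then it has a dominated splitting by Lemma \ref{lem:crit}. By Theorem \ref{thm:local}(i), two points of the orbit lie in the same component of $\Omega$, and hence in the same Fatou component.
\end{proof}

\begin{corollary}
Let $U\subset K^+$ be a Fatou component containing a point $z$ whose limit set $\Lambda$ has no critical points. Then $U$ is an attracting, parabolic or rotation basin.
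\end{corollary}

\begin{proof}
By Corollary \ref{cor:wandering}, $U$ is periodic. Replace $f$ by an iterate for which $U$ is invariant and Section 4 applies to $\Lambda$. After replacing $z$ by a forward image, all points of a ball $B\subset U$ around $z$ have their orbits in $\NN$.

Suppose that some limit map $F=\lim f^{n_j}$ on $U$ is non-constant. Horizontal vectors span the tangent space, so there are $\zeta\in B$ and a small horizontal vector $v$ with $DF(\zeta)v\ne0$. For large $j$, Lemma \ref{lem:thick} applies to the maps $t\mapsto f^{n_j}(\zeta+tv)$ with a fixed $\eps_1$. So $U$ contains balls of a fixed radius around the points $f^{n_j}(\zeta)$. Hence $F(\zeta)\in U$, and we conclude by (A).

Otherwise every limit map is constant. Limit maps commute with $f$, so their values are fixed points. It follows that $|f^{n+1}(z)-f^n(z)|\to0$. As there are finitely many fixed points, $f^n(z)$ converges to one of them, and then so does every orbit in $U$. We conclude by (A) if this point lies in $U$, and by (B) if it does not.
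\end{proof}

\begin{corollary}
Given $\lambda<1$ and an open set containing the critical points, only finitely many attracting cycles avoid this set and have both multipliers of modulus at most $\lambda$.
\end{corollary}

\begin{proof}
The closure of the union of these cycles is a compact invariant set without critical points. Apply Lemma \ref{lem:crit} and Theorem \ref{thm:local}(ii).
\end{proof}

The last statement does not use the size bound. Its proof is close in spirit to arguments in \cite{Du,GP,LRT}.

\begin{corollary}
Let $z\in J$, and suppose that the closure $\Lambda$ of its full orbit contains no critical point. Then $z\in J^*$.
\end{corollary}

\begin{proof}
Pass to an iterate as in Section 4, and fix a saddle $p$. Let $S$ be an arbitrarily small disk around $z$ in $W^s_h(z)$. The map $f^n$ sends $W^s_h(f^{-n}(z))$ into $W^s_h(z)$, contracting it by a factor $\theta^n$. So the derivatives of $f^{-n}|_S$ at $z$ are unbounded, and $S\not\subset K^-$. Since $z\in K^-$, it follows from (C) that $W^u(p)$ crosses $S$ transversally at some point $\zeta$. Note that $\zeta\in K^+$.

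Let $S'$ be an arbitrarily small disk around $\zeta$ in $W^u(p)$, and suppose that $S'\subset K^+$. By equicontinuity, the points of $S'$ close to $\zeta$ have their orbits in $\NN$. Their stable disks give a continuous family of graphs over $\{|y|<h/2\}$ in the chart at $z$. By compatibility the graph through $\zeta$ passes through $z$, and by transversality distinct points near $\zeta$ give disjoint graphs. By Invariance of Domain these graphs fill a neighborhood of $z$. They lie in $K^+$, which contradicts $z\in\partial K^+$.

So $S'$ meets both $K^+$ and its complement, and by (C) it contains a transverse intersection point of $W^s(p)$ and $W^u(p)$. Such points are limits of saddles, and we have found them arbitrarily close to $z$.
\end{proof}

\begin{thebibliography}{ABDPR}

\bibitem[ABDPR]{ABDPR} M. Astorg, X. Buff, R. Dujardin, H. Peters and J. Raissy, \emph{A two-dimensional polynomial mapping with a wandering Fatou component}, Ann. of Math. 184 (2016), 263--313.

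\bibitem[BLS]{BLS} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993), 77--125.

\bibitem[BS1]{BS1} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

\bibitem[BS2]{BS2} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. II: Stable manifolds and recurrence}, J. Amer. Math. Soc. 4 (1991), 657--679.

\bibitem[BB]{BB} P. Berger and S. Biebler, \emph{Emergence of wandering stable components}, J. Amer. Math. Soc. 36 (2023), 397--482.

\bibitem[BR]{BR} L. Bers and H. L. Royden, \emph{Holomorphic families of injections}, Acta Math. 157 (1986), 259--286.

\bibitem[Bu]{Bu} G. Buzzard, \emph{Infinitely many periodic attractors for holomorphic maps of 2 variables}, Ann. of Math. 145 (1997), 389--417.

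\bibitem[CP]{CP} S. Crovisier and E. Pujals, \emph{Critical set for surface diffeomorphisms revisited}, arXiv:2601.08208.

\bibitem[DFLY]{DFLY} D. Damanik, J. Fillman, M. Lukic and W. Yessen, \emph{Characterizations of uniform hyperbolicity and spectra of CMV matrices}, Discrete Contin. Dyn. Syst. Ser. S 9 (2016), 1009--1023.

\bibitem[Du]{Du} R. Dujardin, \emph{A closing lemma for polynomial automorphisms of $\C^2$}, Ast\'erisque 415 (2020); arXiv:1709.01378.

\bibitem[DL]{DL} R. Dujardin and M. Lyubich, \emph{Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$}, Invent. Math. 200 (2015), 439--511.

\bibitem[FM]{FM} S. Friedland and J. Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem[GP]{GP} L. Guerini and H. Peters, \emph{Julia sets of complex H\'enon maps}, Internat. J. Math. 29 (2018).

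\bibitem[KR]{KR} D. Kraus and O. Roth, \emph{Strong submultiplicativity of the Poincar\'e metric}, J. Anal. 24 (2016), 39--50.

\bibitem[LP1]{LP1} M. Lyubich and H. Peters, \emph{Classification of invariant Fatou components for dissipative H\'enon maps}, Geom. Funct. Anal. 24 (2014), 887--915.

\bibitem[LP2]{LP2} M. Lyubich and H. Peters, \emph{Structure of partially hyperbolic H\'enon maps}, J. Eur. Math. Soc. 23 (2021); arXiv:1712.05823.

\bibitem[LRT]{LRT} M. Lyubich, R. Radu and R. Tanase, \emph{Hedgehogs in higher dimensions and their applications}, Ast\'erisque 416 (2020); arXiv:1611.09840.

\bibitem[MSS]{MSS} R. Ma\~n\'e, P. Sad and D. Sullivan, \emph{On the dynamics of rational maps}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983), 193--217.

\bibitem[Mi]{Mi} S. Mitra, \emph{Teichm\"uller spaces and holomorphic motions}, J. Anal. Math. 81 (2000), 1--33.

\bibitem[PRW]{PRW} N. Prochorov, L. Rempe and J. Waterman, \emph{Absence of bounded-orbit wandering domains}, arXiv:2609.28279.

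\bibitem[PRH]{PRH} E. Pujals and F. Rodriguez Hertz, \emph{Critical points for surface diffeomorphisms}, J. Mod. Dyn. 1 (2007), 615--648.

\bibitem[PS]{PS} E. Pujals and M. Sambarino, \emph{On the dynamics of dominated splitting}, Ann. of Math. 169 (2009), 675--739.

\bibitem[Sug]{Sug} T. Sugawa, \emph{The Bers projection and the $\lambda$-lemma}, J. Math. Kyoto Univ. 32 (1992), 701--713.

\bibitem[Su]{Su} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou--Julia problem on wandering domains}, Ann. of Math. 122 (1985), 401--418.

\bibitem[Va]{Va} F. Valenzuela, \emph{On critical point for two dimensional holomorphic systems}, arXiv:1105.0605.

\bibitem[Ye1]{Ye1} Z. Ye, \emph{Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems}, arXiv:2609.23834.

\bibitem[Ye2]{Ye2} Z. Ye, \emph{Hyperbolic area methods in meromorphic dynamics and elliptic polynomial skew products}, arXiv:2609.30067.

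\end{thebibliography}

\end{document}
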